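# The topological type of the homeomorphism groups of Sierpiński carpets and Menger manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homeomorphism group of every Sierpiński carpet and of every Menger manifold of positive dimension is homeomorphic to $\mathfrak E_c^\omega$, the countable power of complete Erdős space. For a noncompact Menger manifold, the group of compactly supported homeomorphisms is homeomorphic to $\mathbb Q\times\mathfrak E_c^\omega$.

## 1. Introduction

All spaces are separable and metrizable, and $\approx$ means "is homeomorphic to". The homeomorphism group $H(M)$ carries the compact-open topology. A homeomorphism is *supported in* $O$ if it is the identity outside $O$. Complete Erdős space is
$$\mathfrak E_c=\{x\in\ell^2: x_k\in\{0,1,\tfrac12,\tfrac13,\dots\}\text{ for all }k\}.$$
Throughout, $n\ge1$. We write $M_n^{n+1}$ for the $n$-dimensional Sierpiński carpet and $\mu^n$ for the $n$-dimensional universal Menger compactum.

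### Previous results

The study of $H(M_1^2)$ and $H(\mu^1)$ as topological spaces goes back to Brechner [Br]. The main known results are as follows.

* Oversteegen and Tymchatyn [OT] proved that the homeomorphism groups of carpets and Menger compacta are almost zero-dimensional, and hence at most one-dimensional.
* Dijkstra [D1] found a gap in Brechner's proof of positive dimension. He gave a new proof by constructing closed copies of $\mathfrak E_c$ in such groups.
* Dijkstra, van Mill and Steprāns [DMS] proved that $\mathfrak E_c^\omega\not\approx\mathfrak E_c$. Their method rules out $\mathfrak E_c$ as the type of these groups and leaves $\mathfrak E_c^\omega$ as the natural candidate.
* Dijkstra [D2] characterized $\mathfrak E_c^\omega$ and proved that it absorbs every nonempty complete almost zero-dimensional factor.
* The subgroups preserving a suitable countable dense set are homeomorphic to rational Erdős space [DM2, DV].

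To my knowledge, the topological type of the full group has remained open in every case, including the planar carpet and the Menger curve.

### New results

**Theorem A.** *Let $M$ be $M_n^{n+1}$ or a nonempty $\mu^n$-manifold. Then $H(M)\approx\mathfrak E_c^\omega$. If $M$ is a $\mu^n$-manifold, the same holds for every closed subgroup of $H(M)$ that contains all homeomorphisms supported in some nonempty open set.*

**Theorem B.** *If $M$ is a noncompact $\mu^n$-manifold, then the subgroup $H_c(M)\subset H(M)$ of compactly supported homeomorphisms is homeomorphic to $\mathbb Q\times\mathfrak E_c^\omega$.*

The intermediate Menger compacta $M^m_n$ with $n+1<m\le 2n$ are not treated here.

### Method

Hernández-Gutiérrez and Zaragoza [HZ] characterize $\mathbb Q\times\mathfrak E_c$ by combining the Lelek functions of [DM2] with van Engelen's method of strata and clopen partitions. They match two strata, cut the complements into clopen pieces, choose new strata in each piece, and repeat with summable errors. In Section 2 we adapt this scheme to a sequence of semicontinuous functions.

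We apply it to the group
$$\Gamma=\Big\{s\in\prod_{k\in\omega}D_k: s\text{ converges in }\mathbb R\Big\},\qquad D_k=2^{-k}\mathbb Z,$$
with the supremum norm. The main new step is to show that $\Gamma^\omega$ is a topological *factor* of $H(M)$ (Section 4). The actions of $\Gamma$ that we use (Section 5) are inspired by Dijkstra's embeddings in [D1]. It is important to allow all convergent sequences, because the parameters that we read off from an arbitrary homeomorphism converge at no prescribed rate.

## 2. A recognition theorem

Our ultrametrics take values in $\{0\}\cup\{2^{-k}:k\in\omega\}$. A *ball* is a closed ball of radius $2^{-k}$. Two balls are nested or disjoint, and each ball lies in only finitely many others.

A *presentation* of a nonempty space $X$ consists of

* a continuous ultrametric $\varrho$ on $X$,
* continuous functions $g_i:X\to[0,\infty)$, $i\in\omega$, that are lower semicontinuous for $\varrho$, and
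* $\varrho$-closed sets $X_0\subset X_1\subset\cdots$ covering $X$, called *strata*,

subject to two conditions.

**(P1)** If $\varrho(x_\nu,x)\to0$ and $g_i(x_\nu)\to g_i(x)$ for every $i$, then $x_\nu\to x$ in $X$.

**(P2)** Every $\varrho$-Cauchy sequence that lies in one stratum, and on which each $g_i$ is bounded, is $\varrho$-convergent.

The presentation is *complete* if $X_0=X$. It is *meagre* if every $X_j$ is nowhere dense in $X$. It is *Lelek* if it satisfies:

**(L)** For all $x\in X_j$, $m\in\omega$, $t_0,\dots,t_{m-1}\ge0$ and $\varepsilon>0$, there is $y\in X_j$ with $\varrho(x,y)<\varepsilon$ and $|g_i(y)-g_i(x)-t_i|<\varepsilon$ for $i<m$.

The functions $e^{-g_i}$ play the role of the Lelek function in [HZ]. The complete case of the next theorem is a variant of Dijkstra's characterization [D2]. One proof covers both cases.

**Theorem 2.1.** *If $X$ and $Y$ have Lelek presentations that are both complete or both meagre, then $\omega^\omega\times X\approx\omega^\omega\times Y$.*

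*Proof.* Replace $X$ by $\omega^\omega\times X$. Use the maximum of $\varrho$ and the usual ultrametric of $\omega^\omega$, the strata $\omega^\omega\times X_j$, and functions that ignore the first coordinate. Do the same for $Y$, and denote its data by $\varrho',g_i',Y_l$. The hypotheses persist, and now neither the spaces nor their strata have isolated points.

*Step 1: cells.* An *$m$-cell* in $X$ is a triple $(U,x,j)$ such that $U$ is $\varrho$-clopen of $\varrho$-diameter at most $2^{-m}$, the *centre* $x$ lies in $U\cap X_j$, and
$$g_i(p)>g_i(x)-2^{-m}\qquad(p\in U,\ i<m).$$
A *child* of this cell is an $(m+1)$-cell $(U',x',j')$ with $U'\subset U$ that is of one of two kinds:

* *old*, meaning $j'=j$;
* *new*, meaning $U'\cap X_j=\emptyset$, which forces $j'>j$.

Shrinking a child to a $\varrho$-clopen set containing its centre gives a child of the same kind.

By lower semicontinuity, every $p\in U$ is the centre of children that are arbitrarily small balls. These can be taken old if $p\in X_j$ and new otherwise. The maximal balls among those underlying a child therefore partition $U$ into countably many children. The same definitions and remarks apply to $Y$.

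*Step 2: matching children.* Let $(U,x,j)$ and $(V,y,l)$ be $m$-cells in $X$ and $Y$. We claim that they have partitions into children that can be matched bijectively, so that matched children are of the same kind and their centres $x',y'$ satisfy
$$\big|(g_i'(y')-g_i(x'))-(g_i'(y)-g_i(x))\big|<2^{1-m}\qquad(i<m).\tag{1}$$

Start with any partitions into children $(U_\lambda,x_\lambda,j_\lambda)$ and $(V_\kappa,y_\kappa,l_\kappa)$. Vary one sufficiently late coordinate of the $\omega^\omega$-part of $y$. This gives points $y^\lambda\in Y_l$, one for each $\lambda$, that have the same $g'$-values as $y$ and are pairwise at the same distance $\delta>0$. We may assume that the ball $B_\lambda$ of radius $\delta/2$ about $y^\lambda$ lies in $V$.

Let $O_\lambda$ be the set of $y'\in B_\lambda$ satisfying (1) with $x'=x_\lambda$. It is open in $Y$. Since $g_i(x_\lambda)-g_i(x)>-2^{-m}$ for $i<m$, condition (L) at $y^\lambda$ with $t_i=(g_i(x_\lambda)-g_i(x))^+$ shows that $O_\lambda$ meets $Y_l$.

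The centres $y_\kappa$ form a closed discrete set. Choose $y^*_\lambda\in O_\lambda$ outside this set, lying in $Y_l$ if $U_\lambda$ is old and outside $Y_l$ if $U_\lambda$ is new. The latter is possible because new children occur only in the meagre case. Choose a child $V_\lambda^*\subset B_\lambda$ with centre $y_\lambda^*$ that is of the same kind as $U_\lambda$ and contains no $y_\kappa$. The sets $V^*_\lambda$ are $\delta$-separated, so their union is $\varrho'$-clopen.

Symmetrically, construct children $U_\kappa^*\subset U$. Now match
$$U_\lambda\setminus\bigcup_\kappa U^*_\kappa\ \longleftrightarrow\ V_\lambda^*,\qquad\quad U_\kappa^*\ \longleftrightarrow\ V_\kappa\setminus\bigcup_\lambda V^*_\lambda,$$
keeping all centres and stratum indices. This proves the claim.

*Step 3: the limit.* Make $X$ and $Y$ into $0$-cells and iterate Step 2. For $p\in X$, let $(U^m,x^m,j^m)$ be the cell of level $m$ containing $p$, and let $(V^m,y^m,l^m)$ be its partner. Lower semicontinuity and the definition of a cell give
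$$g_i(x^m)\to g_i(p).\tag{2}$$
The number $g_i'(y^m)-g_i(x^m)$ is a locally constant function of $p$. By (1), these functions converge uniformly as $m\to\infty$ to a continuous function $\alpha_i:X\to\mathbb R$.

Suppose $p\in X_J$. Passing to a new child raises the stratum index, and a cell of index at least $J$ has no new child containing $p$. So only finitely many $U^m$ are new, and $l^m$ is eventually constant. Also $(y^m)$ is $\varrho'$-Cauchy and $g_i'(y^m)\to g_i(p)+\alpha_i(p)$. By (P2), there is a unique point $h(p)\in\bigcap_mV^m$. By the analogue of (2) in $Y$,
$$g_i'\circ h=g_i+\alpha_i.$$
The map $h$ sends each cell into its partner, so it is continuous for the ultrametrics. By (P1), $h:X\to Y$ is continuous. The symmetric construction gives its continuous inverse. ∎

Call a space $E$ *free* if it has a complete presentation whose functions can be listed as $u,v_0,v_1,\dots$ with the following property. For all $s\in E$ and $t\ge0$, there is a sequence $(s^\nu)$ such that
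$$\varrho(s^\nu,s)\to0,\qquad u(s^\nu)\to u(s)+t,\qquad v_i(s^\nu)\to v_i(s)\ \text{ for all }i.$$

**Lemma 2.2.** *The spaces $\mathfrak E_c$ and $\Gamma$ are free.*

*Proof.* For $\mathfrak E_c$, restrict an ultrametric of the compact space $\{0,1,\frac12,\dots\}^\omega$, and put $u(x)=\|x\|^2$ and $v_i=0$. Coordinatewise convergence together with convergence of norms implies convergence in $\ell^2$, which gives (P1). Fatou's lemma gives (P2). For freeness, follow the first $\nu$ coordinates of $x$ by $\lfloor t\nu^2\rfloor$ coordinates equal to $1/\nu$, and then by zeros.

For $\Gamma$, use the complete ultrametric $\varrho(s,s')=2^{-\min\{k:s_k\ne s'_k\}}$ of $\prod_kD_k$. On this product define $[0,\infty]$-valued lower semicontinuous functions
$$u_m(s)=\sup_{k\ge m}(s_k-s_m),\qquad u=\sum_m2^{-m}u_m,\qquad v_i(s)=\sup\sum_r(s_{a_r}-s_{b_r}-2^{-i})^+.$$
The last supremum is over all finite systems $a_1<b_1\le a_2<b_2\le\cdots$, so $v_i$ is a truncated downward variation.

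On $\Gamma$, the function $u$ is Lipschitz. Each $s\in\Gamma$ has a neighbourhood on which, for some fixed $m$, only pairs with $a_r<m$ contribute to $v_i$. A system contains at most $m$ such pairs, so $v_i$ is finite and locally Lipschitz on $\Gamma$.

Put $s^{[m]}_k=s_{\min(k,m)}$. For every $s\in\prod_kD_k$ we have $v_i(s^{[m]})\uparrow v_i(s)$. Appending the pair $(m,k)$ to systems that end by $m$ gives
$$s_m-s_k\le v_i(s)-v_i(s^{[m]})+2^{-i}\qquad(k>m).\tag{3}$$

*Proof of (P2).* A sequence as in (P2) has a limit $s\in\prod_k D_k$ at which $u$ and all $v_i$ are finite. Since $u(s)<\infty$, the sequence $s$ is bounded above. By (3), for each $i$ we have $s_k\ge s_m-2^{1-i}$ whenever $k>m$ and $m$ is large. Hence $s$ converges.

*Proof of (P1).* Let $s^\nu$ and $s$ be as in (P1). Both $2^{-m}u_m$ and $u-2^{-m}u_m$ are lower semicontinuous, so $u_m(s^\nu)\to u_m(s)$. Given $i$, choose $m$ such that
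$$\sup_{k\ge m}|s_k-s_m|<2^{-i}\quad\text{and}\quad v_i(s)-v_i(s^{[m]})<2^{-i}.$$
For large $\nu$, the sequences $s^\nu$ and $s$ agree through coordinate $m$. Using $u_m$ and (3), we also get $-2^{1-i}\le s_k^\nu-s_m\le2^{-i}$ for all $k>m$. Thus $\|s^\nu-s\|\le3\cdot2^{-i}$ for large $\nu$.

*Freeness.* Since $s^{[m]}\to s$ in $\Gamma$, a diagonal argument lets us assume that $s$ is eventually constant, with limit $s_\infty$. For a dyadic rational $\tau\ge0$, put $s^\nu=s+\tau\mathbf 1_{[\nu,\infty)}$. For large $\nu$ we have $s^\nu\in\Gamma$ and $v_i(s^\nu)=v_i(s)$. Moreover,
$$u(s^\nu)\to\sum_m2^{-m}\max\{u_m(s),\,s_\infty+\tau-s_m\}.$$
The right side is a continuous unbounded function of $\tau\in[0,\infty)$ with value $u(s)$ at $0$. So its values at dyadic $\tau$ approximate every $u(s)+t$, and another diagonal argument finishes the proof. ∎

**Corollary 2.3.** *If $Z$ has a complete presentation, then $Z\times\Gamma^\omega\approx\mathfrak E_c^\omega$. If $Z$ has a meagre presentation, then $Z\times\Gamma^\omega\approx\mathbb Q\times\mathfrak E_c^\omega$.*

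*Proof.* Let $(\varrho_Z,f_i,Z_j)$ be a presentation of $Z$, and let $E$ be free. Give $Z\times E^\omega$ the ultrametric $\max\{\varrho_Z(z,\bar z),\sup_i2^{-i}\varrho(s^i,\bar s^i)\}$, the strata $Z_j\times E^\omega$, and the functions
$$g_i(z,s^0,s^1,\dots)=f_i(z)+u(s^i)+\sum_{a+b=i}v_a(s^b).$$
Condition (P2) holds because all summands are nonnegative. If a finite sum of lower semicontinuous functions converges to its value at the limit point, then so does each summand. This gives (P1). Applying freeness to $s^i$ and $t_i$, for each $i<m$, gives (L).

Thus $Z\times E^\omega$ has a Lelek presentation, which is complete or meagre if that of $Z$ is. A point has a complete presentation. The space $\mathbb Q$ has a meagre one, with a compatible ultrametric, zero functions and finite strata. Theorem 2.1 now gives both conclusions after multiplication by $\omega^\omega$.

Finally, $\Gamma\approx\omega\times\Gamma$, because the coordinate $s_0\in\mathbb Z$ splits off. Also $\mathfrak E_c\approx\omega\times\mathfrak E_c$ by [DM1, Theorem 3.2]. Hence $\Gamma^\omega$ and $\mathfrak E_c^\omega$ both absorb the factor $\omega^\omega$. ∎

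## 3. A presentation of $H(M)$

In Sections 3 and 4, $(M,d)$ is an $n$-dimensional compact metric space in which every nonempty open set contains a topological $n$-sphere. "Sphere" always means $n$-sphere. We give $H(M)$ the supremum metric. The use of spheres to produce clopen subsets of $H(M)$ comes from [OT].

Choose finite open covers of $M$ whose meshes tend to $0$ and whose nerves have dimension at most $n$. Each $n$-simplex $\{U_0,\dots,U_n\}$ of one of these nerves determines an elementary cocycle, and hence a class $c\in\check H^n(M;\mathbb Z/2)$. It also determines the nonempty open set $W=U_0\cap\dots\cap U_n$. List the resulting pairs as $(c_i,W_i)$, $i\ge1$. Then $\operatorname{diam}W_i\to0$, and the following hold.

1. If $S$ is a sphere and $c_i|S\ne0$, then $S$ meets $W_i$.
2. Every sphere $S$ has $c_i|S\ne0$ for some $i$. Indeed, the traces of our covers are cofinal among the open covers of $S$, so the classes $c_i|S$ generate $\check H^n(S;\mathbb Z/2)$.
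3. For fixed $i$, the map $x\mapsto x^*c_i$ is locally constant on $H(M)$, and $c_i|S=0$ whenever $\operatorname{diam}S$ is small enough. This is because $c_i$ is pulled back from a compact polyhedron, and sufficiently close maps into that polyhedron are homotopic.

Fix points $p_i\in W_i$. For a sphere $S$ define
$$\ell(S)=\min\{i:c_i|S\ne0\},\qquad p(S)=p_{\ell(S)}.$$
Properties 1–3 immediately give the following.

**Lemma 3.1.** *For each sphere $S$, both $\ell(xS)$ and $p(xS)$ are locally constant functions of $x\in H(M)$. If $\operatorname{diam}S_\nu\to0$, then $\ell(S_\nu)\to\infty$ and $\operatorname{diam}(S_\nu\cup W_{\ell(S_\nu)})\to0$.*

For $x,y\in H(M)$, put $\varrho(x,y)=2^{-i}$, where $i$ is least with $x^*c_i\ne y^*c_i$. Put $\varrho(x,y)=0$ if there is no such $i$.

**Lemma 3.2.** *For open $U,V\subset M$, the set $\{x:xU\cap V\ne\emptyset\}$ is $\varrho$-open. Moreover, $\varrho$ is the ultrametric of a complete presentation of $H(M)$ in which every sequence as in (P2) converges in $H(M)$.*

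*Proof.* Suppose $xU\cap V\ne\emptyset$. By Lemma 3.1, a small sphere near a point of $U\cap x^{-1}V$ gives $S\subset U$ with $W_i\subset V$, where $i=\ell(xS)$. If $y^*c_i=x^*c_i$, then $c_i|yS\ne0$, so $yU$ meets $V$. This proves the first assertion. It follows that $\varrho$ separates points, so it is a continuous ultrametric.

Define
$$\eta_i(x)=\sup_{a\ne b}\frac{(d(xa,xb)-2^{-i})^+}{d(a,b)},\qquad f_i(x)=\eta_i(x)+\eta_i(x^{-1}).$$
Near a given $x$, only pairs with $d(a,b)$ bounded away from zero contribute to $\eta_i$. So $f_i$ is finite and continuous.

For $r\ge0$, the inequality $\eta_i(x)>r$ says that the graph of $x$ contains points $(a,a')$ and $(b,b')$ with $d(a',b')-2^{-i}>r\,d(a,b)$. This persists for every homeomorphism whose graph meets small boxes about these two points. By the first assertion, it is a $\varrho$-open condition. The same applies to $\eta_i(x^{-1})$, so $f_i$ is lower semicontinuous for $\varrho$.

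If each $f_i$ is bounded on a sequence, then the sequence and its inverses are equicontinuous. By Arzelà–Ascoli it is relatively compact in $H(M)$. If it is also $\varrho$-Cauchy, it has only one cluster point, and so it converges in $H(M)$. This proves (P1) and (P2). ∎

In particular, every nonempty closed subset of $H(M)$ inherits a complete presentation.

## 4. Splitting off $\Gamma^\omega$

A *slide* is a continuous homomorphism $\sigma:\Gamma\to H(M)$ for which there are an embedding $e:[-\infty,\infty]\to M$ and spheres $S_{k,t}\subset M$, for $k\in\omega$ and $t\in D_k$, such that:

**(S1)** $\sigma(s)S_{k,t}=S_{k,t+s_k}$ for all $s,k,t$.

**(S2)** For each $\varepsilon>0$, only finitely many pairs $(k,t)$ satisfy $\operatorname{diam}(S_{k,t}\cup\{e(t)\})\ge\varepsilon$.

The slide is *supported in* $O$ if every $\sigma(s)$ is. In that case all $S_{k,t}$ lie in $O$. Indeed, a point of $S_{k,t}$ fixed by $\sigma(\Gamma)$ would lie in every $S_{k,t'}$. By (S2), it would then equal both $e(-\infty)$ and $e(\infty)$.

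**Proposition 4.1.** *For every slide there is a continuous map $\Phi:H(M)\to\Gamma$ such that $\Phi(x)$ depends only on the indexed family of sets $(xS_{k,t})$, and*
$$\Phi(x\sigma(s))=\Phi(x)+s.$$

*Proof.* Define positive weights
$$w_k(x,t)=d\big(p(xS_{k,t}),\,p(xS_{k,t+1})\big)+\frac1{\ell(xS_{k,t})}\qquad(t\in D_k),$$
$$w(x,t)=d\big(xe(t),\,xe(t+1)\big)\qquad(t\in\mathbb R).$$
The function $w(x,\cdot)$ is continuous and tends to $0$ at $\pm\infty$. Each $w_k(\cdot,t)$ is locally constant. We also have:

$(*)$ For every $x$ and $\varepsilon>0$, there are a neighbourhood $N$ of $x$ and a finite set $F$ such that $|w_k(y,t)-w(x,t)|<\varepsilon$ for all $y\in N$ and $(k,t)\notin F$.

To see this, let $\delta>0$ and let $N$ be the $\delta/2$-neighbourhood of $x$. By (S2) and the uniform continuity of $x$, outside a finite set of pairs the sphere $yS_{k,t}$ lies within $\delta$ of $xe(t)$ for all $y\in N$. For small $\delta$, Lemma 3.1 gives $(*)$.

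In particular, $w_k(x,t)\to0$ as $|t|\to\infty$. Put
$$\bar w_k(x,t)=\Big(w_k(x,t)-\tfrac12\max_{t'}w_k(x,t')\Big)^+,$$
and define $\bar w$ from $w$ in the same way. The function $\bar w_k(x,\cdot)$ is nonzero and finitely supported. Take its barycentre and round:
$$\beta_k(x)=\frac{\sum_{t\in D_k}t\,\bar w_k(x,t)}{\sum_{t\in D_k}\bar w_k(x,t)},\qquad\Phi_k(x)=2^{-k}\big\lfloor-2^k\beta_k(x)\big\rfloor\in D_k.$$
By (S1), $w_k(x\sigma(s),t)=w_k(x,t+s_k)$. Hence $\beta_k(x\sigma(s))=\beta_k(x)-s_k$. Since $s_k\in D_k$, we get $\Phi_k(x\sigma(s))=\Phi_k(x)+s_k$.

Each $\Phi_k$ is locally constant. Indeed, by $(*)$ there are $T$ and a neighbourhood of $x$ on which
$$w_k(y,t)<\tfrac12\max_{t'}w_k(x,t')\qquad\text{for }|t|>T.$$
On a smaller neighbourhood, the finitely many remaining weights are constant. There $\bar w_k(y,\cdot)=\bar w_k(x,\cdot)$.

Now let $y_\nu\to x$ and $k_\nu\to\infty$. By $(*)$,
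$$\sup_{t\in D_{k_\nu}}|w_{k_\nu}(y_\nu,t)-w(x,t)|\to0.$$
So the maxima converge to $\max_t w(x,t)>0$, and the same uniform convergence holds for the truncated weights. For large $\nu$, the supports of the truncated weights lie in one bounded interval. Convergence of Riemann sums gives
$$\Phi_{k_\nu}(y_\nu)\longrightarrow\Phi_\infty(x):=-\frac{\int t\,\bar w(x,t)\,dt}{\int\bar w(x,t)\,dt}.$$

Taking $y_\nu=x$ shows that $\Phi(x)=(\Phi_k(x))_k$ belongs to $\Gamma$. The general case shows that for every $\varepsilon>0$ there are $k_0$ and a neighbourhood of $x$ on which $|\Phi_k(y)-\Phi_\infty(x)|<\varepsilon$ for all $k\ge k_0$. The first $k_0$ coordinates are locally constant, so $\Phi$ is continuous for the supremum norm. ∎

A *null sequence of slides* is a sequence of slides $\sigma_i$ supported in pairwise disjoint open sets $O_i$ with $\operatorname{diam}O_i\to0$. For $\mathbf s=(s^i)\in\Gamma^\omega$, let $\boldsymbol\sigma(\mathbf s)$ equal $\sigma_i(s^i)$ on each $O_i$ and the identity elsewhere. The finite products $\sigma_0(s^0)\cdots\sigma_m(s^m)$ converge uniformly to $\boldsymbol\sigma(\mathbf s)$, uniformly in $\mathbf s$. Thus $\boldsymbol\sigma:\Gamma^\omega\to H(M)$ is a continuous homomorphism.

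**Theorem 4.2.** *Given a null sequence of slides, there is a closed set $Z\subset H(M)$ such that $(z,\mathbf s)\mapsto z\boldsymbol\sigma(\mathbf s)$ is a homeomorphism*
$$(Z\cap G)\times\Gamma^\omega\longrightarrow G$$
*for every subgroup $G\supset\boldsymbol\sigma(\Gamma^\omega)$ of $H(M)$. If $G$ is also closed, then $G\approx\mathfrak E_c^\omega$.*

*Proof.* Let $\boldsymbol\Phi:H(M)\to\Gamma^\omega$ have as coordinates the maps of Proposition 4.1 for the slides $\sigma_i$. The spheres of the $i$th slide lie in $O_i$, so
$$\boldsymbol\Phi(x\boldsymbol\sigma(\mathbf s))=\boldsymbol\Phi(x)+\mathbf s.$$
Put $Z=\boldsymbol\Phi^{-1}(0)$. The map in the statement has the continuous inverse
$$x\longmapsto\big(x\,\boldsymbol\sigma(-\boldsymbol\Phi(x)),\ \boldsymbol\Phi(x)\big).$$
If $G$ is closed, then $Z\cap G$ has a complete presentation by Lemma 3.2, and Corollary 2.3 applies. ∎

## 5. Construction of slides

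### 5.1. A shear of a suspension

For $s\in\Gamma$, let $\hat s:[0,1]\to\mathbb R$ be the continuous function with
$$\hat s(0)=\lim_k s_k,\qquad \hat s(2^{-k-2})=s_k,\qquad \hat s=0\text{ on }[\tfrac12,1],$$
that is affine between consecutive powers of $\frac12$. Let $\chi$ be the standard Cantor function, and put $\theta_s=\hat s\circ\chi$. The map $s\mapsto\theta_s$ is additive, and $\|\theta_s\|\le\|s\|$.

Let $C$ be the part of the middle-thirds Cantor set in $[0,\frac13]$. By a *gap* we mean a component of $[0,\frac13]\setminus C$. Then:

* $\theta_s=0$ on $[\frac13,1]$.
* For each gap $J$ there is $\tau_J>0$ such that every $\theta_s$ is constant on $J$, with value in $\tau_J\mathbb Z$. Indeed, this value is a fixed rational linear combination of at most two coordinates of $s$.
* On the gap $J_k=(3^{-k-2},2\cdot3^{-k-2})$ we have $\theta_s=s_k$. We take $\tau_{J_k}=2^{-k}$.

Suppose we are given a compactum $B$, a map $r:B\to[0,1]$, and points $b_k\to b_\infty$ with $r(b_k)\in J_k$. Let $\Sigma=(B\times\mathbb R)\cup\{\pm\infty\}$ be the suspension of $B$. The group $\Gamma$ acts continuously on $\Sigma$, fixing the poles, by
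$$s\cdot(b,t)=\big(b,\ t+\theta_s(r(b))\big).$$
For a gap $J$, call $R_J=r^{-1}(J)\times\mathbb R$ a *zone*. On $R_J$ the action is by translations in $\tau_J\mathbb Z$. The arc given by $e(t)=(b_\infty,t)$ and $e(\pm\infty)=\pm\infty$ misses all zones.

We will verify (S2) using the following observation.

$(**)$ Suppose compact sets $T_k\subset R_{J_k}$ converge to the point $(b_\infty,0)$. Then for each $\varepsilon>0$, only finitely many of the sets $(T_k+t)\cup\{e(t)\}$, with $k\in\omega$ and $t\in D_k$, have diameter at least $\varepsilon$ in $\Sigma$.

Indeed, for large $|t|$ these sets are near a pole, uniformly in $k$. For bounded $t$, they are uniformly small once $k$ is large.

### 5.2. Carpets

We use the theorem of Whyburn [Wh] and Cannon [Ca] in the following form.

> Take pairwise disjoint smooth closed $(n+1)$-balls in $S^{n+1}$ whose union is dense and whose diameters tend to $0$. Then the complement of their interiors is homeomorphic to $M_n^{n+1}$.

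Cannon excluded $S^4$. That case also holds, by Quinn's annulus theorem; see [NW, Theorem 1.2].

**Proposition 5.1.** *The carpet $M_n^{n+1}$ has a null sequence of slides.*

*Proof.* Let $B$ be the closed unit ball of $\mathbb R^n$, let $r(b)=|b|$ and $b_\infty=0$, and choose any $b_k$ with $|b_k|\in J_k$. The uniformly continuous map
$$(b,t)\longmapsto(b/\cosh t,\ \tanh t)$$
identifies $\Sigma$ with the closed unit ball of $\mathbb R^{n+1}$, and is a diffeomorphism on the interior. The action fixes the boundary pointwise.

Place pairwise disjoint scaled copies $\Sigma_i$ of this ball in $\mathbb R^{n+1}\subset S^{n+1}$, converging to a point. Extend each action by the identity.

Enumerate all zones of all the $\Sigma_i$. In a zone $R_J$, a *row* is the family of $\tau_J\mathbb Z$-translates of a closed Euclidean ball in $R_J\subset\mathbb R^n\times\mathbb R$ of diameter less than $\tau_J$. In each zone we choose disjoint rows with dense union. To do so, run through a countable base of the zone. Whenever a basic set misses the previous rows, add the row of a small ball inside it. The new row misses the previous ones by translation invariance.

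We impose two further requirements.

* In each copy of $R_{J_k}$, the first row is generated by a ball of radius less than $2^{-k-1}$ centred at $(b_k,0)$.
* All members of the $l$th row in the $j$th zone have diameter less than $2^{-j-l}$ in $S^{n+1}$. This is possible by uniform continuity.

Each row converges to the poles, so the chosen balls form a null family. All the actions are trivial outside the closure of the union of the zones. In that open set, add any null family of disjoint round closed balls with dense union.

Remove the interiors of all these balls. The result is homeomorphic to $M_n^{n+1}$, is invariant under every action, and contains the arc $e$ of each $\Sigma_i$. In each $\Sigma_i$, let $S_{k,t}$ be the boundary of the removed ball centred at $(b_k,t)$. Then (S1) is clear, and (S2) follows from $(**)$. ∎

### 5.3. Menger compacta

We use the following published results. See also [Ch, Chapter 4].

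**(M1)** (Bestvina [Be].) A compactum is homeomorphic to $\mu^n$ if and only if it is $n$-dimensional, $(n-1)$-connected, $LC^{n-1}$, and has the disjoint $n$-cells property. The last condition says that any two maps from $I^n$ can be approximated by maps with disjoint images. In a $\mu^n$-manifold, this approximation is possible for maps from any compact polyhedra of dimension at most $n$.

**(M2)** (Bestvina [Be].) A $UV^{n-1}$ surjection $\mu^n\to\mu^n$ is a uniform limit of homeomorphisms. This applies in particular if all fibres are $(n-1)$-connected and $LC^{n-1}$.

**(M3)** (Dranishnikov [Dr].) There is a surjection $\psi$ from $\mu^n$ onto the Hilbert cube $Q$ with two properties. First, the preimage of every $LC^{n-1}$ compactum is a $\mu^n$-manifold. Second, $\psi$ is *polyhedrally $n$-soft*: for a compact polyhedral pair $(K,K_0)$ with $\dim K\le n$ and a map $g:K\to Q$, every lift of $g|K_0$ extends to a lift of $g$.

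We also use the standard controlled extension property of an $LC^{n-1}$ compactum $Y$.

**(E)** For every $\varepsilon>0$ there is $\delta>0$ such that, if $g:I^n\to Y$ is a map and $K\subset I^n$ is closed, then every map $K\to Y$ that is $\delta$-close to $g|K$ extends to a map that is $\varepsilon$-close to $g$.

**Proposition 5.2.** *Every nonempty open set $O\subset\mu^n$ supports a slide.*

*Proof.* We build an action on a space of dimension $n+1$. We then resolve that space equivariantly over the set where the action is periodic or trivial.

*Step 1: the base space.* Let $B=\mu^n$. By classical theorems of Hurewicz, there is a map $f:B\to\mathbb R^n$ with zero-dimensional fibres, and such a map does not lower the dimension of closed subsets. Fix $b_\infty\in B$, and let $r(b)$ be $|f(b)-f(b_\infty)|$, rescaled to have maximum $1$. The compact set $f(r^{-1}C)$ has empty interior in $\mathbb R^n$, so
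$$\dim r^{-1}C\le n-1.$$
Every neighbourhood of $b_\infty$ contains a nondegenerate continuum through $b_\infty$, and $r$ is nonconstant on it. So we can choose $b_k\to b_\infty$ with $r(b_k)\in J_k$. Form $\Sigma$ and its action as in 5.1.

The suspension $\Sigma$ is $(n-1)$-connected and $LC^{n-1}$. It also has the disjoint $n$-cells property. Indeed, $B$ is an absolute extensor in dimension $n$. So the part of a map $I^n\to\Sigma$ lying beyond a level $B\times\{\pm T\}$ can be replaced by a map into that level, which is a small change if $T$ is large. After doing this to two maps, perturb their $B$-coordinates to have disjoint images.

Let $P$ be the copy of $\mu^n$ containing $O$. Form the wedge $W=\Sigma\vee P$ by identifying a point $p_0\in O$ with a point $(b,0)$ such that $r(b)=1$. Then $W$ is $(n-1)$-connected and $LC^{n-1}$. Let $\Gamma$ act trivially on $P$. Put
$$A=(r^{-1}C\times\mathbb R)\cup\{\pm\infty\},\qquad\Omega=W\setminus A.$$
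The set $A$ is closed and invariant, contains the arc $e$, and has dimension at most $n$. Also, $\Sigma$ is a neighbourhood of $A$ in $W$.

*Step 2: the resolution.* The set $\Omega$ is the disjoint union of the zones and one further open set, on which the action is trivial. Define an invariant map $q:\Omega\to Q$ as follows. On $R_J$, compose $(b,t)\mapsto(b,\exp(2\pi it/\tau_J))$ with an embedding $B\times S^1\to Q$. On the remaining open set, use an embedding of $W$ in $Q$. Let
$$N'=\{(w,y)\in\Omega\times\mu^n:q(w)=\psi(y)\}.$$
Locally, $q$ is a homeomorphism onto an open subset of an $LC^{n-1}$ compactum in $Q$. The same is true of $q|\Omega\cap\Sigma$. By (M3), both $N'$ and its part over $\Omega\cap\Sigma$ are $\mu^n$-manifolds.

Regard $\mu^n$ as a subset of $\mathbb R^{2n+1}$, and embed $N'$ in $W\times\mathbb R^{2n+1}$ by
$$(w,y)\longmapsto(w,\ \operatorname{dist}(w,A)\,y).$$
Adding $A\times\{0\}$, which we identify with $A$, gives a compactum $N=N'\cup A$ with a projection $\pi:N\to W$. By the countable sum theorem, $\dim N=n$. By construction,
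$$\text{a sequence in $N$ converges to $a\in A$ if and only if its projection does.}\tag{4}$$
Let $\Gamma$ act on $N'$ by $s\cdot(w,y)=(s\cdot w,y)$, and on $A$ as before. By (4), this is a continuous action on $N$.

The map $\pi$ is polyhedrally $n$-soft. To see this, take $g:K\to W$ and a lift over $K_0$. Triangulate the open set $g^{-1}\Omega$ locally finitely, with $K_0\cap g^{-1}\Omega$ as a subcomplex. Extend the lift simplex by simplex, applying (M3) to $qg$. On $g^{-1}A$ the lift is forced, and it is continuous there by (4).

Lifting null-homotopies shows that $N$ and $\pi^{-1}\Sigma$ are $(n-1)$-connected. Together with (4), it also shows that they are $LC^{n-1}$ at the points of $A$. At all other points they are locally $\mu^n$-manifolds. So both spaces are $LC^{n-1}$.

*Step 3: disjoint cells.* For closed $F\subset N$, let $\mathcal D(F)$ be the open set of pairs $(g_1,g_2)\in C(I^n,N)^2$ with
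$$g_1(I^n)\cap g_2(I^n)\cap F=\emptyset.$$
By Baire's theorem, it suffices to show that $\mathcal D(F)$ is dense when $F\subset N'$ is compact and when $F=A$. Fix $g_1,g_2$.

Suppose $F\subset N'$. Choose compact polyhedral neighbourhoods $K_i$ of $g_i^{-1}F$ with $g_i(K_i)\subset N'$. By (M1), approximate the maps $g_i|K_i$ by maps with disjoint images. Extend these by (E), staying so close to $g_i$ that the image of $I^n\setminus K_i$ still misses $F$. The resulting pair lies in $\mathcal D(F)$.

Suppose $F=A$, and let $\varepsilon>0$. By (4) and compactness, there is $\delta>0$ such that two points of $N$ are $\varepsilon$-close whenever their projections are $\delta$-close and within $2\delta$ of $A$. Choose compact polyhedral neighbourhoods $K_i'\subset\operatorname{int}K_i$ of $g_i^{-1}A$ such that $\pi g_i(K_i)$ lies in $\Sigma$ and within $\delta$ of $A$.

Since $W$ retracts onto $\Sigma$, the disjoint $n$-cells property of $\Sigma$ gives arbitrarily close approximations of the maps $\pi g_i|K_i'$ with disjoint images. By (E) in $W$, we obtain maps $\bar g_i:I^n\to W$ that are $\delta$-close to $\pi g_i$, agree with $\pi g_i$ off $\operatorname{int}K_i$, and satisfy
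$$\bar g_1(K_1')\cap\bar g_2(K_2')=\emptyset,\qquad\bar g_i^{-1}A\subset K_i'.$$
Lift $\bar g_i$ to a map that agrees with $g_i$ off $\operatorname{int}K_i$. The two lifts are $\varepsilon$-close to $g_1,g_2$ and form a pair in $\mathcal D(A)$.

By (M1), $N\approx\mu^n$.

*Step 4: the slide and its support.* Choose spheres $S_{k,0}\subset\pi^{-1}R_{J_k}$ whose projections converge to $(b_\infty,0)$. On $\pi^{-1}R_{J_k}$, the action of $s$ depends only on $s_k$. So we may define $S_{k,t}=s\cdot S_{k,0}$ for any $s$ with $s_k=t$. Then (S1) holds. Since the arc $e$ lies in $A$, condition (S2) follows from $(**)$, (4) and compactness.

We now have a slide on $N$ supported in $\pi^{-1}\Sigma$. Compose $\pi$ with the map $W\to P$ that collapses $\Sigma$ to $p_0$. The fibres of this surjection $N\to P$ are $\pi^{-1}\Sigma$ and copies of fibres of $\psi$. All of them are $(n-1)$-connected and $LC^{n-1}$. By (M2), some homeomorphism $N\to P$ carries $\pi^{-1}\Sigma$ into $O$. Conjugating the slide by this homeomorphism completes the proof. ∎

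## 6. Proofs of the main theorems

Carpets and $\mu^n$-manifolds are $n$-dimensional, and each of their nonempty open subsets contains an $n$-sphere. This is clear from the self-similar models.

For a $\mu^n$-manifold $M$, let $M^+$ be $M$ if $M$ is compact, and its one-point compactification otherwise. Then $M^+$ satisfies the hypotheses of Sections 3 and 4. In the noncompact case, $M$ is locally compact and locally connected, so $H(M)$ is topologically the closed subgroup of $H(M^+)$ fixing infinity [Ar].

**Proof of Theorem A.** For carpets, apply Proposition 5.1 and Theorem 4.2.

Let $M$ be a $\mu^n$-manifold. Let $G$ be a closed subgroup of $H(M)$ containing all homeomorphisms supported in a nonempty open set $O$. Inside a compact subset of $O$ lying in one chart, choose disjoint nonempty open sets $O_i$ with diameters tending to $0$. By Proposition 5.2, each $O_i$ supports a slide, which we extend by the identity to $M^+$. Then $\boldsymbol\sigma(\Gamma^\omega)\subset G$, and Theorem 4.2 gives $G\approx\mathfrak E_c^\omega$. ∎

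**Proof of Theorem B.** Choose slides as above. Choose compact sets $K_j\subset\operatorname{int}K_{j+1}$ that cover $M$, with $\bigcup_iO_i\subset K_0$. Let $G_j$ be the group of homeomorphisms supported in $K_j$, so that $G=H_c(M)=\bigcup_jG_j$.

Each $G_j$ is $\varrho$-closed in $H(M^+)$. Indeed, if $x$ moves a point outside $K_j$, there are disjoint open sets $U\subset M^+\setminus K_j$ and $V$ with $xU\cap V\ne\emptyset$. By Lemma 3.2, this condition defines a $\varrho$-neighbourhood of $x$, and that neighbourhood misses $G_j$.

By Proposition 5.2, $G$ contains nontrivial homeomorphisms with arbitrarily small supports outside $K_j$. So the closed subgroup $G_j$ is not open in $G$, and is therefore nowhere dense in $G$.

The homeomorphism $(Z\cap G)\times\Gamma^\omega\to G$ of Theorem 4.2 carries $(Z\cap G_j)\times\Gamma^\omega$ onto $G_j$. Hence $Z\cap G_j$ is nowhere dense in $Z\cap G$. It is also $\varrho$-closed in $Z\cap G$ and closed in $H(M^+)$. With these strata, the data of Lemma 3.2 restrict to a meagre presentation of $Z\cap G$. Corollary 2.3 gives $H_c(M)\approx\mathbb Q\times\mathfrak E_c^\omega$. ∎
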